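\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\e}{\mathrm{e}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\Ct}{{\rm C}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}
\allowdisplaybreaks[2]

\begin{document}

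\begin{center}
{\Large\sc The Largest Eigenvalue of Real Multi-Spiked Matrix Models:\\[2pt]
Exact Distributions and Painlev\'e II Formulas}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

{\bf Abstract.} We give an explicit formula for the limiting distribution of the largest eigenvalue of a real Wishart matrix with any fixed number $r$ of spikes in the critical window of the Baik--Ben Arous--P\'ech\'e transition. For complex data such a formula is due to Baik. For real data an explicit formula was known only for $r\le1$. The new formula has the shape of the Tracy--Widom formula for the orthogonal ensemble, with the Hastings--McLeod function replaced by $\tr(\A^{-1}\B)$. Here $\A$ and $\B$ are matrices of order $r+1$ whose entries are single real integrals of the solution of the Painlev\'e II Lax pair. The formula is the limit of an exact identity, valid for Wishart and $F$ matrices with arbitrary population covariance, which expresses the law of the largest real eigenvalue through the laws of largest complex eigenvalues. In finite dimension, this identity replaces the classical zonal polynomial series by one linear system and one quadrature. The proof uses a contour integral for hypergeometric functions of matrix arguments, in which each population eigenvalue becomes a square-root factor in the weight of an orthogonal ensemble.

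\section{Introduction}

The largest eigenvalue of a sample covariance matrix is a basic statistic in principal component analysis and signal detection. Its null distribution fixes the level of a test, and its distribution under a non-identity covariance $\mathbf{\Sigma}$ fixes the power. The standard alternative in high dimension is the spiked model \cite{Johnstone}, where $\mathbf{\Sigma}$ has a fixed number $r$ of eigenvalues different from one. The limiting power passes from trivial to full as the spikes cross a critical window, discovered by Baik, Ben Arous and P\'ech\'e \cite{BBP}. Inside that window the limit law is an $r$-parameter deformation of the Tracy--Widom law.

For complex data everything is explicit. The distribution function in dimension $n$ is an $n\times n$ determinant for every $\mathbf{\Sigma}$ \cite{Khatri}. The critical limit is a Fredholm determinant \cite{BBP}, and Baik \cite{Baik} expressed it through Painlev\'e II for every $r$.

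For real data much less is available. In finite dimension the distribution function is a hypergeometric function of a matrix argument \cite{Constantine,Muirhead}. There is a convenient Pfaffian when $\mathbf{\Sigma}=\I_n$ \cite{Chiani}. For other $\mathbf{\Sigma}$ one sums zonal polynomials \cite{Koev}, integrates a differential system of rank $2^n$ \cite{HNTT}, or uses approximations for one spike \cite{JN}. In the critical limit, Mo \cite{Mo} treated $r=1$ and obtained a contour integral of the square root of a determinant. Bloemendal and Vir\'ag \cite{BV1,BV2} proved that the limit exists for every $r$. They characterized it through a random Schr\"odinger operator, a diffusion, and a boundary value problem in $r+1$ variables. Multilevel limits have been studied recently in \cite{LS}. To our knowledge, no explicit formula for the real limit law has been found for any $r\ge2$.

This paper supplies such a formula for every $r$ (Theorem \ref{th:painleve}), and also covers coinciding spikes (Theorem \ref{th:mult}). Both results follow from an identity in finite dimension (Theorem \ref{th:exact}). It states that the logarithmic derivative of the real distribution function is one half of an average of its complex counterpart, taken over covariances that interlace with $\mathbf{\Sigma}$. The identity needs no spiked structure, and it also holds for Roy's largest root in the comparison of two covariance matrices.

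The starting point is the idea of Passemier, McKay and Chen \cite{PMC}, who extended a formula of Onatski \cite{Onatski}. If one argument of a hypergeometric function of two matrices has deficient rank, the function is a contour integral in which the eigenvalues of the other argument appear only through a product of one-variable factors. Tools for classical ensembles can then be applied with a modified weight. In \cite{PMC} the deficient argument carries the spikes, and the goal is a central limit theorem for linear statistics of complex matrices. We apply the representation to the distribution function of the largest eigenvalue, and let the \emph{other} argument carry the covariance. The deficient argument is then a multiple of a projection, so the contour integral is itself an orthogonal ensemble. For Wishart matrices this integral was also derived by Wirtz, Kieburg and Guhr \cite{WKG}, who pointed to its square roots as the obstacle in the real case.

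We remove the square roots by integration by parts. Passing from orthogonal to unitary ensembles in this way is an established technique \cite{Widom,AFNvM}. It was used in \cite{Mo}, and it is related to the decimation identities of \cite{FR}. The new step is to treat the finitely many remaining terms as Cauchy transforms over the gaps between the branch points, and to recognize each of them as a new population eigenvalue of a \emph{complex} model. The resulting integrands are positive, so the limit can be taken with probabilistic estimates.

{\em Notation.} Boldface denotes vectors and matrices, $\A^\dag$ is the conjugate transpose, and $\A<\B$ means that $\B-\A$ is positive definite. The index $\beta$ equals $1$ for real data and $2$ for complex data. We put $\iota=\sqrt{-1}$ and $\Delta(\bz)=\prod_{i<j}(z_j-z_i)$. Complex powers take their principal values.

\section{A Contour-Integral Identity Between Orthogonal and Unitary Ensembles}\label{sec:contour}

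Fix integers $m,n\ge1$, a number $x>0$, and a vector $\by=(y_1,\dots,y_n)$ with positive entries. We treat two cases together:
\begin{align*}
\phi_x(z)=\begin{cases}\e^{xz}, & \text{Case A,}\\ (1-xz)^{-\nu}\ \text{ with }\nu\ge m, & \text{Case B.}\end{cases}
\end{align*}
The symbol $\phi_x(z)^{\beta/2}$ stands for $\e^{\beta xz/2}$ or $(1-xz)^{-\beta\nu/2}$. Choose $0<c<1/x$. Let $\Ct$ consist of the two rays $c+\e^{\pm2\pi\iota/3}[0,\infty)$, oriented upwards, and let $\prec$ be the order along $\Ct$. Define
\begin{align}
W_\beta(z;\by)&=\phi_x(z)^{\beta/2}\,z^{-1-\beta(m-1)/2}\prod_{s=1}^n(z+y_s)^{-\beta/2},\nonumber\\
Z_\beta(x;\by)&=\int_{z_1\prec\cdots\prec z_m}\Delta(\bz)^\beta\prod_{j=1}^mW_\beta(z_j;\by)\,\dif z_j.\label{eq:Z}
\end{align}
On $\Ct$, the function $|z|^{\beta(m-1)}|W_\beta|$ decays exponentially in Case A, and like $|z|^{-1-\beta(\nu+n-m+1)/2}$ in Case B. Hence \eqref{eq:Z} converges absolutely and may be differentiated in $x$ under the integral sign. Both $Z_\beta$ and $\partial_xZ_\beta$ stay bounded when some $y_s$ tend to zero.

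\begin{remark}
Take matrices of order $n+m+1$, with $\mathbf{X}$ a multiple of a projection of rank $m$ and $\mathbf{Y}={\rm diag}(-y_1,\dots,-y_n,0,\dots,0)$. Then \eqref{eq:Z} has the integrand given by \cite[Lemma 1]{PMC} for ${}_0F_0^{(2/\beta)}(\mathbf{X},\mathbf{Y})$ in Case A, and for ${}_1F_0^{(2/\beta)}(\beta(\nu+n)/2;\mathbf{X},\mathbf{Y})$ in Case B. We use an open contour to avoid the parity condition in that lemma, and we prove directly the representation that we need (Lemma \ref{le:cdf}).
\end{remark}

\subsection{The identity}

The first lemma is an orthogonality property of the mean characteristic polynomial of an orthogonal ensemble. It is a form of the usual skew-orthogonality, stated so as to hold for both parities of $m$.

\begin{lemma}\label{le:orth}
Let $\psi$ be continuous on $\Ct$ with $\int_\Ct(1+|z|)^m|\psi(z)|\,|\dif z|<\infty$, and put
\begin{align}\label{eq:Q}
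Q(z)=\int_{z_1\prec\cdots\prec z_m}\Delta(\bz)\prod_{j=1}^m(z-z_j)\psi(z_j)\,\dif z_j .
\end{align}
Suppose that $\Phi$ is a primitive along $\Ct$ of $p\,\psi$, where $p$ is a polynomial of degree at most $m$, and that $\Phi$ tends to zero at both ends of $\Ct$. Then $\int_\Ct Q\,\Phi\,\psi\,\dif z=0$.
\end{lemma}
\begin{proof}See Section \ref{sec:porth}.\end{proof}

Let $\tilde y_1<\dots<\tilde y_M$ be the distinct entries of $\by$, with multiplicities $k_1,\dots,k_M$, and put $\tilde y_0=0$. For $\bt$ in the box
\[
\mathcal{B}=(\tilde y_0,\tilde y_1)\times(\tilde y_1,\tilde y_2)\times\cdots\times(\tilde y_{M-1},\tilde y_M),
\]
let $\by[\bt]$ be the vector obtained from $\by$ on replacing one copy of each $\tilde y_i$ by $t_i$. Set
\begin{align}\label{eq:omega}
\omega_x(t)=\phi_x(-t)^{-1/2}\,t^{(m-1)/2}\prod_{i=1}^M|t-\tilde y_i|^{k_i/2-1},\qquad 0<t<\tilde y_M .
\end{align}

\begin{lemma}\label{le:main}
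Assume $M\le m$, and let $\dif\Omega_x(\bt)=\Delta(\bt)\prod_{i=1}^M\omega_x(t_i)\,\dif t_i$. Then
\begin{align}\label{eq:main}
2\,\partial_xZ_1(x;\by)\int_{\mathcal{B}}Z_2(x;\by[\bt])\,\dif\Omega_x(\bt)
=Z_1(x;\by)\int_{\mathcal{B}}\partial_xZ_2(x;\by[\bt])\,\dif\Omega_x(\bt).
\end{align}
\end{lemma}
\begin{proof}See Section \ref{sec:pmain}.\end{proof}

Here and in all later formulas of this type, the derivative does not act on the weight.

\section{Distribution of the Largest Eigenvalue}

\subsection{Matrix models and exact distributions}

Let $\G$ be an $n\times m$ matrix with independent centered Gaussian columns of covariance $\mathbf{\Sigma}>0$. The columns are real if $\beta=1$ and circularly symmetric complex if $\beta=2$. Let $\by$ list the eigenvalues of $\mathbf{\Sigma}^{-1}$. We study two models.
\begin{list}{$\bullet$}{\leftmargin=2em}
\item {\em Model A: Wishart.} The matrix is $\bS=\G\G^\dag$.
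\item {\em Model B: Multivariate $F$.} The matrix is $\bS\bS_0^{-1}$, where $\bS_0$ is an independent $n\times n$ Wishart matrix over the same field, with identity covariance and $m_0\ge n$ degrees of freedom. We put $\nu=m+m_0-n$.
\end{list}
They correspond to Cases A and B of Section \ref{sec:contour}. By invariance we may take $\mathbf{\Sigma}$ diagonal. Write $P_\beta(x;\by)=\Prob(\lambda_{\max}\le x)$ for the distribution function of the largest eigenvalue. It is positive for $x>0$.

\begin{lemma}\label{le:cdf}
There is a constant $K_\beta\ne0$, depending only on $\beta$ and $m$, such that in both models
\[
P_\beta(x;\by)=K_\beta\,Z_\beta(x;\by)\prod_{s=1}^ny_s^{\beta m/2}.
\]
\end{lemma}
\begin{proof}See Section \ref{sec:pcdf}.\end{proof}

Inserting Lemma \ref{le:cdf} into Lemma \ref{le:main} gives at once the following theorem.

\begin{theorem}\label{th:exact}
Consider Model A or B, and suppose that $\mathbf{\Sigma}$ has at most $m$ distinct eigenvalues. For every $x>0$,
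\begin{align}\label{eq:exact}
\frac{\partial}{\partial x}\ln P_1(x;\by)=\frac12\,
\frac{\displaystyle\int_{\mathcal{B}}\partial_xP_2(x;\by[\bt])\,\Delta(\bt)\prod_{i=1}^Mt_i^{-m}\omega_x(t_i)\,\dif t_i}
{\displaystyle\int_{\mathcal{B}}P_2(x;\by[\bt])\,\Delta(\bt)\prod_{i=1}^Mt_i^{-m}\omega_x(t_i)\,\dif t_i}\,.
\end{align}
\end{theorem}

The hypothesis is automatic when $m\ge n$. For a simple spectrum the integrals factor.

\begin{corollary}\label{co:det}
Let $m\ge n$ and $0=y_0<y_1<\dots<y_n$. Put $\chi(u)=\e^{-u}$ for Model A and $\chi(u)=(1+u)^{-\nu-1}$ for Model B. For $1\le i,j\le n$ define
\begin{gather*}
D_{ij}(x)=\int_{y_{i-1}}^{y_i}\omega_x(t)\int_0^xu^{m-n+j-1}\chi(tu)\,\dif u\,\dif t,\\
d_i(x)=\int_{y_{i-1}}^{y_i}\omega_x(t)\chi(tx)\,\dif t,\qquad e_j(x)=x^{m-n+j-1}.
\end{gather*}
Then $\mathbf{D}(x)$ is invertible for all $x>0$, and
\[
P_1(x;\by)=\exp\left(-\frac12\int_x^\infty\mathbf{e}(u)^T\mathbf{D}(u)^{-1}\mathbf{d}(u)\,\dif u\right).
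\]
\end{corollary}
\begin{proof}See Section \ref{sec:pdet}.\end{proof}

The inner integrals in $D_{ij}$ are incomplete gamma or beta functions, and the order of $\mathbf{D}$ does not depend on the sample sizes.

\subsection{Painlev\'e formula for the critical limit}\label{sec:limit}

We now consider Model A in the following regime.

\begin{assumption}\label{as:crit}
The eigenvalues of $\mathbf{\Sigma}$ are $1+\delta_1,\dots,1+\delta_r,1,\dots,1$ with $r\ge0$ fixed, and $m,n\to\infty$. With $\mu=(m^{-1/2}+n^{-1/2})^{-2/3}$,
\[
\mu\bigl(1-\delta_i\sqrt{m/n}\bigr)\to w_i\in\mathbb{R},\qquad 1\le i\le r .
\]
\end{assumption}

We use two published results. The first is the limit theorem of \cite{BV2}; see \cite{BBP} for $\beta=2$. Under Assumption \ref{as:crit},
\begin{align}\label{eq:BV}
\frac{\mu^2}{\sqrt{mn}}\Bigl(\lambda_{\max}-(\sqrt m+\sqrt n)^2\Bigr)
\end{align}
converges in law, and the limiting distribution function $F_\beta(s;\bw)$ depends only on $\beta$ and $\bw=(w_1,\dots,w_r)$. For $r=0$ it is the Tracy--Widom function $F_\beta(s)$.

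The second is Baik's formula. Let $q$ be the Hastings--McLeod solution of $q''=sq+2q^3$, with $q(s)\sim{\rm Ai}(s)$ as $s\to+\infty$. It is positive and real analytic, and
\[
F_2(s)=\exp\left(-\int_s^\infty(u-s)q(u)^2\,\dif u\right).
\]
Let $f(s,v)$ and $g(s,v)$ be the solution of the Lax pair
\begin{align}\label{eq:lax}
\frac{\partial}{\partial s}\begin{pmatrix}f\\g\end{pmatrix}=\begin{pmatrix}0&q\\q&-v\end{pmatrix}\begin{pmatrix}f\\g\end{pmatrix},\qquad
\frac{\partial}{\partial v}\begin{pmatrix}f\\g\end{pmatrix}=\begin{pmatrix}q^2&-vq-q'\\-vq+q'&v^2-s-q^2\end{pmatrix}\begin{pmatrix}f\\g\end{pmatrix}
\end{align}
with $f(s,0)=g(s,0)=\exp(-\int_s^\infty q)$. Put $f_j=(v+\partial_s)^jf$. Then \cite[Theorem 1.1]{Baik}, in the sign convention of \cite{BV1}, reads
\begin{align}\label{eq:baik}
F_2(s;v_0,\dots,v_r)=F_2(s)\,\frac{\det\bigl(f_j(s,v_i)\bigr)_{i,j=0}^r}{\Delta(\bv)},
\end{align}
where a limit is taken if some $v_i$ coincide. In particular $F_2(\,\cdot\,;\bv)$ is a real analytic distribution function, and is therefore strictly positive.

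Our main result is the real counterpart of \eqref{eq:baik}.

\begin{theorem}\label{th:painleve}
Let $r\ge0$ and $-\infty=w_0<w_1<\dots<w_r<w_{r+1}=+\infty$. For $0\le i,j\le r$ define
\begin{align*}
A_{ij}(s)&=\int_{w_i}^{w_{i+1}}f_j(s,v)\,\frac{\e^{-v^3/6+sv/2}}{\prod_{l=1}^r|v-w_l|^{1/2}}\,\dif v,\\
B_{ij}(s)&=\int_{w_i}^{w_{i+1}}\partial_sf_j(s,v)\,\frac{\e^{-v^3/6+sv/2}}{\prod_{l=1}^r|v-w_l|^{1/2}}\,\dif v .
\end{align*}
These integrals converge absolutely, $\det\A(s)>0$, and for every real $s$
\begin{align}\label{eq:painleve}
F_1(s;\bw)^2=F_2(s)\exp\left(-\int_s^\infty\tr\bigl(\A(u)^{-1}\B(u)\bigr)\,\dif u\right).
\end{align}
\end{theorem}
\begin{proof}See Section \ref{sec:ppainleve}.\end{proof}

\begin{remark}[No spike]
The pair $\e^{v^3/3-sv}\bigl(g(s,-v),f(s,-v)\bigr)$ solves the second system in \eqref{eq:lax} and agrees with $(f,g)$ at $v=0$, so it equals $(f,g)$. Hence $f$ and $g$ have the same integral against $\e^{-v^3/6+sv/2}\,\dif v$. Since $\partial_sf=qg$, for $r=0$ we get $B_{00}/A_{00}=q$. Thus \eqref{eq:painleve} reduces to $F_1(s)^2=F_2(s)\exp(-\int_s^\infty q)$, the formula of Tracy and Widom \cite{TW}.
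\end{remark}

\begin{remark}[One spike]
Let $\mathbf{a},\mathbf{b},\mathbf{c}\in\mathbb{R}^2$ list the integrals of $f$, $g$ and $vf$, respectively, against $\e^{-v^3/6+sv/2}|v-w_1|^{-1/2}\,\dif v$ over $(-\infty,w_1)$ and $(w_1,\infty)$. Since $f_1=vf+qg$ and $\partial_sf_1=q^2f+q'g$,
\[
\tr(\A^{-1}\B)=\frac{q\det(\mathbf{b},\mathbf{c})+q'\det(\mathbf{a},\mathbf{b})}{\det(\mathbf{a},\mathbf{c})+q\det(\mathbf{a},\mathbf{b})}.
\]
\end{remark}

\subsection{Coinciding spikes}

Let $\bw$ have distinct entries $\tilde w_1<\dots<\tilde w_M$ with multiplicities $k_1,\dots,k_M$, where $M=0$ is allowed. Let $\mathcal{V}$ be the set of $\bv=(v_0,\dots,v_M)$ with
\[
v_0<\tilde w_1<v_1<\dots<\tilde w_M<v_M .
\]
Let $\bw[\bv]$ be the list of $r+1$ numbers formed by $v_0,\dots,v_M$ and $k_i-1$ copies of each $\tilde w_i$. For a function $h$ on $\mathcal{V}$ put
\[
\langle h\rangle_s=\int_{\mathcal{V}}h(\bv)\,\Delta(\bv)\prod_{i=0}^M\rho_s(v_i)\,\dif v_i,\qquad
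\rho_s(v)=\e^{-v^3/6+sv/2}\prod_{l=1}^M|v-\tilde w_l|^{k_l/2-1}.
\]

\begin{theorem}\label{th:mult}
For every $r\ge0$, $\bw\in\mathbb{R}^r$ and $s\in\mathbb{R}$,
\begin{align}\label{eq:mult}
F_1(s;\bw)=\exp\left(-\frac12\int_s^\infty\frac{\bigl\langle\partial_uF_2(u;\bw[\bv])\bigr\rangle_u}{\bigl\langle F_2(u;\bw[\bv])\bigr\rangle_u}\,\dif u\right),
\end{align}
and all the integrals converge.
\end{theorem}
\begin{proof}See Section \ref{sec:pmult}.\end{proof}

Together with \eqref{eq:baik}, this is again a Painlev\'e II formula. When all $r$ spikes sit exactly at the threshold, the brackets are double integrals, whatever the value of $r\ge1$.

\section{Proofs of the Results}

\subsection{Proof of Lemma \ref{le:orth}}\label{sec:porth}

Since $\deg p\le m$, the determinant with rows $(p(\zeta_i),1,\zeta_i,\dots,\zeta_i^m)$, $0\le i\le m+1$, vanishes identically. Expand it along the first column, multiply by $\prod_i\psi(\zeta_i)$, and integrate over $\zeta_0\prec\dots\prec\zeta_{m+1}$.

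In the term containing $p(\zeta_i)$, call the other variables $u_0\prec\dots\prec u_m$, and let $u_{-1}$ and $u_{m+1}$ denote the ends of $\Ct$. The integral over $\zeta_i$ gives $\Phi(u_i)-\Phi(u_{i-1})$. As $\Phi$ vanishes at the ends,
\[
\sum_{i=0}^{m+1}(-1)^i\bigl(\Phi(u_i)-\Phi(u_{i-1})\bigr)=2\sum_{i=0}^m(-1)^i\Phi(u_i).
\]
Therefore
\begin{align}\label{eq:alt}
\sum_{i=0}^m\int_{u_0\prec\cdots\prec u_m}(-1)^i\Delta(\mathbf{u})\,\Phi(u_i)\prod_{j=0}^m\psi(u_j)\,\dif u_j=0 .
\end{align}
In the $i$th term put $z=u_i$ and call the other variables $z_1\prec\dots\prec z_m$. Then $(-1)^i\Delta(\mathbf{u})=(-1)^m\Delta(\bz)\prod_j(z-z_j)$. The sum over $i$ lets $z$ range over all of $\Ct$. So the left side of \eqref{eq:alt} is $(-1)^m\int_\Ct Q\,\Phi\,\psi\,\dif z$. \qed

\subsection{Proof of Lemma \ref{le:main}}\label{sec:pmain}

Put $(\tau,\kappa)=(0,1)$ in Case A and $(\tau,\kappa)=(x,\nu)$ in Case B, and let $\sigma(z)=1-\tau z$. In both cases
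\begin{align}\label{eq:logder}
\partial_x\ln\phi_x(z)=\frac{\kappa z}{\sigma(z)},\qquad \partial_z\ln\phi_x(z)=\frac{\kappa x}{\sigma(z)}.
\end{align}
Let $Q$ be the polynomial \eqref{eq:Q} for the weight $\psi=W_1(\,\cdot\,;\by)/\sigma$. This weight satisfies the integrability condition of Lemma \ref{le:orth}. Define
\[
R(z)=z\prod_{i=1}^M(z+\tilde y_i)\,W_1(z;\by),\qquad a=\frac{R}{\psi},\qquad b=\frac{R'}{\psi}.
\]
Then
\[
a(z)=z\,\sigma(z)\prod_{i=1}^M(z+\tilde y_i),\qquad
\frac{b(z)}{a(z)}=\frac{\kappa x}{2\sigma(z)}+\frac{1-m}{2z}+\sum_{i=1}^M\frac{1-k_i/2}{z+\tilde y_i}.
\]
Thus $a$ and $b$ are polynomials, with $\deg a\le M+2$ and $\deg b\le M+1$.

\subsubsection{Orthogonality relations}
Let $h_1,\dots,h_m$ be the $m-M$ monomials $1,z,\dots,z^{m-M-1}$, followed by the $M$ Cauchy transforms
\[
\int_{\tilde y_{i-1}}^{\tilde y_i}\frac{\omega_x(t)}{z+t}\,\dif t,\qquad 1\le i\le M .
\]
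We show that Lemma \ref{le:orth} applies to $\Phi=hR$ for each $h$ in this list.

On $\Ct$ we have $h=O(|z|^{m-M-1})$, because $M\le m$. Hence $\Phi=O(|z|^m|W_1|)$, which tends to zero at both ends. Also $\Phi'=(ah'+bh)\psi$. It remains to see that $ah'+bh$ is a polynomial of degree at most $m$. For the monomials this follows from the degrees of $a$ and $b$.

For a Cauchy transform, write $h(z)=\int_I\vartheta(\zeta)(z-\zeta)^{-1}\dif\zeta$, with $I=(-\tilde y_i,-\tilde y_{i-1})$ and $\vartheta(\zeta)=\omega_x(-\zeta)$. By \eqref{eq:omega}, $\vartheta'/\vartheta=-b/a$ on $I$, so $(a\vartheta)'=(a'-b)\vartheta$. Moreover $\vartheta$ is integrable, and $a\vartheta$ vanishes at both ends of $I$. Consequently
\[
0=\int_I\frac{\partial}{\partial\zeta}\frac{a(\zeta)\vartheta(\zeta)}{z-\zeta}\,\dif\zeta
=\int_I\left[\frac{a'(\zeta)-b(\zeta)}{z-\zeta}+\frac{a(\zeta)}{(z-\zeta)^2}\right]\vartheta(\zeta)\,\dif\zeta .
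\]
Adding this to $ah'+bh$ gives
\[
(ah'+bh)(z)=\int_I\left[\frac{b(z)-b(\zeta)}{z-\zeta}-\frac{a(z)-a(\zeta)-a'(\zeta)(z-\zeta)}{(z-\zeta)^2}\right]\vartheta(\zeta)\,\dif\zeta .
\]
The bracket is a polynomial in $z$ and $\zeta$, of degree at most $M\le m$ in $z$, as required.

Lemma \ref{le:orth} now yields
\begin{align}\label{eq:relations}
\int_\Ct Q\,h_i\,R\,\psi\,\dif z=0,\qquad 1\le i\le m .
\end{align}
The weight $R\psi$ contains no square roots. Indeed, for every $\bt\in\mathcal{B}$,
\begin{align}\label{eq:noroots}
R(z)\psi(z)=\frac{\phi_x(z)}{\sigma(z)\,z^m}\prod_{i=1}^M(z+\tilde y_i)^{1-k_i}
=\frac{W_2(z;\by[\bt])}{\sigma(z)}\prod_{i=1}^M(z+t_i).
\end{align}

\subsubsection{Solution of the relations}
Let $\mathbf{N}$ be the $m\times(m+1)$ matrix with entries $\int_\Ct z^jh_iR\psi\,\dif z$, where $1\le i\le m$ and $0\le j\le m$. By \eqref{eq:relations}, the coefficient vector of $Q$ lies in its kernel. Let $\widetilde Q(z)$ be the determinant of $\mathbf{N}$ bordered by the last row $(1,z,\dots,z^m)$. The coefficient vector of $\widetilde Q$ also lies in the kernel, and if $\widetilde Q\ne0$ the kernel has dimension one. In all cases, $Q$ and $\widetilde Q$ are linearly dependent.

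By the Andr\'eief identity,
\[
\widetilde Q(z)=\int_{z_1\prec\cdots\prec z_m}\Delta(\bz)\det\bigl(h_i(z_j)\bigr)_{i,j=1}^m\prod_{j=1}^m(z-z_j)R(z_j)\psi(z_j)\,\dif z_j .
\]
The Cauchy--Vandermonde determinant gives, with a sign depending only on $m$ and $M$,
\[
\det\bigl(h_i(z_j)\bigr)_{i,j=1}^m=\pm\int_{\mathcal{B}}\frac{\Delta(\bz)}{\prod_{i=1}^M\prod_{j=1}^m(z_j+t_i)}\,\dif\Omega_x(\bt).
\]
We combine these with \eqref{eq:noroots}. Fubini's theorem applies because $\Omega_x$ is a finite measure and $\Ct$ stays away from the negative axis. The result is
\begin{align}\label{eq:Qtilde}
\widetilde Q(z)=\pm\int_{\mathcal{B}}\dif\Omega_x(\bt)\int_{z_1\prec\cdots\prec z_m}\Delta(\bz)^2\prod_{j=1}^m(z-z_j)\frac{W_2(z_j;\by[\bt])}{\sigma(z_j)}\,\dif z_j .
\end{align}

For a polynomial $p$ of degree at most $m$, let $p^*$ be the polynomial $p^*(u)=u^mp(1/u)$. Define linear functionals by $\Lambda_0p=p^*(\tau)$ and $\Lambda_1p=-\kappa\,(p^*)'(\tau)$. For $p(z)=\prod_j(z-z_j)$ they give
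\[
\Lambda_0p=\prod_{j=1}^m\sigma(z_j),\qquad \Lambda_1p=\prod_{j=1}^m\sigma(z_j)\sum_{j=1}^m\frac{\kappa z_j}{\sigma(z_j)}.
\]
From \eqref{eq:Q}, \eqref{eq:logder} and \eqref{eq:Qtilde} we therefore get
\begin{align*}
\Lambda_0Q&=Z_1(x;\by), & \Lambda_0\widetilde Q&=\pm\int_{\mathcal{B}}Z_2(x;\by[\bt])\,\dif\Omega_x(\bt),\\
\Lambda_1Q&=2\,\partial_xZ_1(x;\by), & \Lambda_1\widetilde Q&=\pm\int_{\mathcal{B}}\partial_xZ_2(x;\by[\bt])\,\dif\Omega_x(\bt),
\end{align*}
with the same sign in both places. Linear dependence gives $\Lambda_1Q\cdot\Lambda_0\widetilde Q=\Lambda_0Q\cdot\Lambda_1\widetilde Q$, which is \eqref{eq:main}. \qed

\subsection{Proof of Lemma \ref{le:cdf}}\label{sec:pcdf}

We use Fourier inversion on $m\times m$ matrices, as in \cite{WKG}. In Model A let $\U=\I_m$. In Model B let $\U$ be an $m\times m$ Wishart matrix with identity covariance and $\nu$ degrees of freedom, independent of $\G$. Given $\U$, the determinant of $x\U-\G^\dag\G$ is a nonzero polynomial in the real coordinates of $\G$, so it is almost surely nonzero. We claim that
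\begin{align}\label{eq:dual}
P_\beta(x;\by)=\Prob(\G^\dag\G<x\U).
\end{align}
This is clear in Model A.

For Model B, recall the following fact \cite[Theorem 3.2.11]{Muirhead}, which holds over both fields. Let $\mathbf{E}$ be Wishart of order $d$, with identity covariance and $k\ge d$ degrees of freedom, and let $\mathbf{H}$ be $d'\times d$ of rank $d'$. Then $(\mathbf{H}\mathbf{E}^{-1}\mathbf{H}^\dag)^{-1}$ is Wishart with covariance $(\mathbf{H}\mathbf{H}^\dag)^{-1}$ and $k-d+d'$ degrees of freedom. Condition on $\G$. If $m\ge n$, it follows that $\G\U^{-1}\G^\dag$ has the law of $\bS^{1/2}\bS_0^{-1}\bS^{1/2}$. If $m<n$, it follows that $\G^\dag\bS_0^{-1}\G$ has the law of $(\G^\dag\G)^{1/2}\U^{-1}(\G^\dag\G)^{1/2}$. Either statement gives \eqref{eq:dual}.

For self-adjoint $\V$ put $\Theta(\V)=\Prob(\G^\dag\G-x\U<\V)$. This function is continuous at $\V=\mathbf{0}$, where it equals $P_\beta(x;\by)$. Let $\mathbf{Z}=c\I_m+\iota\mathbf{T}$ with $\mathbf{T}$ self-adjoint, and let $z_1,\dots,z_m$ be the eigenvalues of $\mathbf{Z}$. Gaussian integration and the matrix gamma integral give
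\begin{align*}
\int\e^{-\frac\beta2\tr\mathbf{Z}\V}\,\Theta(\V)\,\dif\V
&=\E\Bigl[\e^{-\frac\beta2\tr\mathbf{Z}(\G^\dag\G-x\U)}\Bigr]\int_{\V>0}\e^{-\frac\beta2\tr\mathbf{Z}\V}\,\dif\V\\
&={\rm const}\cdot\prod_{s=1}^ny_s^{\beta m/2}\prod_{j=1}^mW_\beta(z_j;\by).
\end{align*}
The case $\mathbf{T}=\mathbf{0}$ shows that $\e^{-\beta c\tr\V/2}\Theta(\V)$ is integrable. An integrable function is recovered at each point of continuity by Fourier inversion with a Gaussian cutoff. We apply this at $\V=\mathbf{0}$ and pass to the eigenvalues of $\mathbf{T}$:
\[
P_\beta(x;\by)=K_\beta\prod_{s=1}^ny_s^{\beta m/2}\,\lim_{\varepsilon\downarrow0}\int_{z_1\prec\cdots\prec z_m}\Delta(\bz)^\beta\prod_{j=1}^m\e^{\varepsilon(z_j-c)^2}W_\beta(z_j;\by)\,\dif z_j ,
\]
where the path is the line $c+\iota\mathbb{R}$.

After expanding $\Delta^\beta$ into monomials, this is a finite sum of iterated integrals of analytic functions of one variable. In the two sectors between the line and $\Ct$, these functions have Gaussian decay, since ${\rm Re}\,(z-c)^2\le-|z-c|^2/2$ there. Cauchy's theorem, applied to the successive primitives, lets us replace the line by $\Ct$. On $\Ct$ we let $\varepsilon\downarrow0$ by dominated convergence. \qed

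\subsection{Proof of Corollary \ref{co:det}}\label{sec:pdet}

Here $M=n$ and $\by[\bt]=\bt$. For $m\ge n$, the joint eigenvalue density of the complex model is a constant, independent of $\bt$, times
\[
\frac{\prod_it_i^m}{\Delta(\bt)}\,\det\bigl(\chi(t_i\lambda_j)\bigr)_{i,j=1}^n\,\Delta(\boldsymbol{\lambda})\prod_j\lambda_j^{m-n};
\]
see \cite{James,GR}. The Andr\'eief identity gives the classical formula
\[
\Delta(\bt)\prod_it_i^{-m}\,P_2(x;\bt)=K\det\left(\int_0^xu^{m-n+j-1}\chi(t_iu)\,\dif u\right)_{i,j=1}^n ,
\]
with $K$ independent of $x$ and $\bt$. Each $t_i$ occurs in one row and ranges over its own interval. So the denominator in \eqref{eq:exact} is $K\det\mathbf{D}$, and $\mathbf{D}$ is invertible because this denominator is positive. Differentiating row by row, the numerator is $K\det\mathbf{D}\cdot\tr(\mathbf{D}^{-1}\mathbf{d}\,\mathbf{e}^T)$. Now integrate \eqref{eq:exact} over $(x,\infty)$. \qed

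\subsection{Proof of Theorem \ref{th:mult}}\label{sec:pmult}

\subsubsection{Scaling}
The limit of \eqref{eq:BV} is the same for all sequences satisfying Assumption \ref{as:crit}. We may therefore take $m=n=N$, so that $\mu=(N/4)^{1/3}$. Put
\[
x_N(s)=4N+4\mu s,\qquad t_N(v)=\frac{1+\xi}{2},\qquad \xi=\frac{v}{2\mu}\in(-1,1).
\]
Let $\by$ consist of $t_N(w_1),\dots,t_N(w_r)$ and $N-r$ ones. Assumption \ref{as:crit} holds, because $\mu(2-1/t_N(v))\to v$.

For large $N$, the vector $\by$ has $M+1$ distinct entries. The map $t_N$ identifies the box $\mathcal{B}$ with $\mathcal{V}_N=\mathcal{V}\cap(-2\mu,2\mu)^{M+1}$. Under this identification, $\by[\bt]$ consists of $t_N(\bw[\bv])$ and $N-r-1$ ones. Put $H_N(s;\bv)=P_2(x_N(s);\by[\bt])$. By the limit theorem,
\begin{align}\label{eq:ptw}
H_N(s;\bv)\to F_2(s;\bw[\bv])\qquad\text{for all }s\in\mathbb{R},\ \bv\in\mathcal{V}.
\end{align}

Let $J_N(v)=N({\rm artanh}\,\xi-\xi)$. This function is odd and has the sign of $v$, and
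\begin{align}\label{eq:J}
|J_N(v)|\ge|v|^3/6,\qquad J_N(v)\to v^3/6\ \text{ locally uniformly.}
\end{align}
At $x=x_N(s)$ and $t=t_N(v)$, the weight $t^{-N}\omega_x(t)$ equals, up to a factor independent of $v$,
\[
\rho_{N,s}(v)=\e^{-J_N(v)+sv/2}\,(1+\xi)^{-1/2}(1-\xi)^{-1-r/2}\prod_{l=1}^M|v-\tilde w_l|^{k_l/2-1}.
\]
This converges to $\rho_s(v)$. Theorem \ref{th:exact} now reads
\begin{align}\label{eq:scaled}
\frac{\partial}{\partial s}\ln P_1(x_N(s);\by)=\frac12\,
\frac{\int_{\mathcal{V}_N}\partial_sH_N(s;\bv)\,\Delta(\bv)\prod_i\rho_{N,s}(v_i)\,\dif v_i}
{\int_{\mathcal{V}_N}H_N(s;\bv)\,\Delta(\bv)\prod_i\rho_{N,s}(v_i)\,\dif v_i}.
\end{align}
The weight grows like $\e^{|J_N(v)|}$ for large negative $v$. By interlacing, only $v_0$ can enter that region. The next lemma shows that $H_N$ decays there at twice this rate.

\subsubsection{A uniform bound for the complex model}

\begin{lemma}\label{le:tail}
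For each compact interval $I$ there are constants $C$ and $N_0$ with the following property. For $N\ge N_0$, $s\in I$ and $\bv\in\mathcal{V}_N$, with $v_-=\min(v_0,0)$,
\begin{align}\label{eq:tail}
H_N(s;\bv)+\partial_sH_N(s;\bv)\le C\exp\bigl(-2|J_N(v_-)|+C|v_-|\bigr).
\end{align}
Moreover, $\partial_sH_N(s;\bv)\to\partial_sF_2(s;\bw[\bv])$ for all $s\in\mathbb{R}$ and $\bv\in\mathcal{V}$.
\end{lemma}

\begin{proof}
{\em Bound on $H_N$.} Since $H_N\le1$, we may assume $v_0<0$. Put $t=t_N(v_0)<1/2$. We have $\G^\dag\G=\sum_ly_l^{-1}\mathbf{g}_l\mathbf{g}_l^\dag$ with independent standard Gaussian vectors $\mathbf{g}_l$, so $P_2(x;\by)$ is nondecreasing in each $y_l$. Hence
\begin{align}\label{eq:mono}
H_N(s;\bv)\le P_2(x_N(s);t,1,\dots,1).
\end{align}

We use last passage percolation. Give the sites of an $N\times N$ grid independent exponential weights, with rate $y_l$ in row $l$. By \cite[Proposition 6.1]{BBP}, the maximal weight of an up-right path joining opposite corners has distribution function $P_2(\,\cdot\,;\by)$.

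Consider now the grid $\{0,\dots,N\}\times\{0,\dots,N-1\}$. Put weight zero at the origin. Give the other sites independent exponential weights, of rate $t$ at the sites $(i,0)$, rate $1/2$ at the sites $(0,j)$, and rate $1$ elsewhere. Let $L$, $L_{\rm h}$ and $L_{\rm v}$ be the last passage times to $(N,N-1)$ from $(0,0)$, $(1,0)$ and $(0,1)$. Then $L=\max(L_{\rm h},L_{\rm v})$, and Harris's inequality gives
\begin{align}\label{eq:harris}
\Prob(L_{\rm h}\le x)\,\Prob(L_{\rm v}\le x)\le\Prob(L\le x).
\end{align}
At $x=x_N(s)$, the first factor is the right side of \eqref{eq:mono}. For the second, enlarge the grid of $L_{\rm v}$ to a square of side $N+1$. This dominates $L_{\rm v}$ by the largest eigenvalue for $m=n=N+1$ and $\by=(1/2,1,\dots,1)$. So $\liminf_N\Prob(L_{\rm v}\le x_N(s))\ge F_2(s;0)>0$. By monotonicity in $s$, the second factor is bounded below uniformly on $I$ for large $N$.

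For the right side of \eqref{eq:harris} we use an identity of Rains \cite{Rains}, with the proof of \cite{EJS}:
\begin{align}\label{eq:rains}
\E\,\e^{(t-1/2)L}=(2t)^N(2-2t)^{-(N-1)}.
\end{align}
Let $L_0$ be the sum of the weights at the sites $(i,0)$. Changing their rate from $t$ to $1/2$ turns the left side into $(2t)^N\,\E\,\e^{(t-1/2)(L-L_0)}$. The new model is stationary, and by the Burke property \cite{BCS}, $L-L_0$ is a sum of $N-1$ independent exponentials of rate $1/2$. This proves \eqref{eq:rains}. Markov's inequality now gives
\[
\Prob(L\le x_N(s))\le\e^{(1/2-t)x_N(s)}(2t)^N(2-2t)^{-(N-1)}=(2-2t)\,\e^{2J_N(v_0)-sv_0}.
\]
With \eqref{eq:mono} and \eqref{eq:harris}, this is the bound \eqref{eq:tail} for $H_N$.

{\em Log-concavity.} Given the ordered eigenvalues $\boldsymbol{\lambda}$ of a unitarily invariant Hermitian matrix, the eigenvalues of its leading principal submatrices are uniform on the Gelfand--Tsetlin polytope. That polytope has volume proportional to $\Delta(\boldsymbol{\lambda})$ \cite{Baryshnikov}. The diagonal entries of the matrix are linear functions of this array. For $m=n$, the complex matrix $\bS$ has density proportional to $\exp(-\sum_ly_lS_{ll})$ on $\bS>0$. So its full array has a density proportional to $\Delta(\boldsymbol{\lambda})$ times the exponential of a linear function, on a convex cone. This density is log-concave. By Pr\'ekopa's theorem \cite{Prekopa}, both $H=H_N(\,\cdot\,;\bv)$ and its derivative $H'$ are log-concave.

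By \eqref{eq:ptw}, the concave functions $\ln H_N$ converge pointwise to a finite differentiable function. Hence their derivatives converge as well. This proves the last assertion of the lemma.

{\em Bound on $\partial_sH_N$.} We first show that
\begin{align}\label{eq:dens}
H(s+1)<\tfrac12\quad\Longrightarrow\quad H'(s)\le2H(s+1).
\end{align}
Assume $H(s+1)<1/2$ and $H'(s)>0$. If $H'(s+1)\le H'(s)/2$, log-concavity gives $H'(u+1)\le H'(u)/2$ for all $u\ge s$. Integrating gives $1-H(s+1)\le1/2$, a contradiction. So $H'(s+1)>H'(s)/2$. By log-concavity $H'\ge H'(s)/2$ on $[s,s+1]$, and \eqref{eq:dens} follows.

Apply the bound on $H_N$ to the interval $I+1$. By \eqref{eq:J}, there is $T>0$ such that $H(s+1)<1/2$ whenever $s\in I$ and $v_0\le-T$. For such $v_0$, \eqref{eq:dens} gives \eqref{eq:tail}.

If $v_0>-T$, all entries of $\bw[\bv]$ exceed $-T$. Compare with $r+1$ spikes at $-T$, using monotonicity in $\by$ and the positivity of $F_2(\,\cdot\,;-T,\dots,-T)$. This gives
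\begin{align}\label{eq:lower}
H(s-1)\ge c_0>0\qquad(s\in I,\ v_0>-T)
\end{align}
for large $N$, with $c_0$ independent of $N$, $s$ and $\bv$. By concavity of $\ln H$,
\[
H'(s)\le H'(s)/H(s)\le\ln H(s)-\ln H(s-1)\le-\ln c_0 .
\]
Since $J_N$ is uniformly bounded on $[-T,0]$, this completes the proof of \eqref{eq:tail}.
\end{proof}

\subsubsection{Passage to the limit}
We have $(1-|\xi|)^{-1}\le\e^{2\,{\rm artanh}|\xi|}\le\e^{2+2|J_N(v)|/N}$. For $N\ge2r+4$ it follows that
\[
(1+\xi)^{-1/2}(1-\xi)^{-1-r/2}\le(1-|\xi|)^{-1-r/2}\le\e^{r+2}\,\e^{|J_N(v)|/2}.
\]
We bound the integrands in \eqref{eq:scaled} one variable at a time, for $s$ in a compact interval. A positive $v_i$ contributes $\e^{-|J_N|+|J_N|/2}$. A negative $v_0$ contributes $\e^{|J_N|+|J_N|/2-2|J_N|}$, by Lemma \ref{le:tail}. A negative $v_i$ with $i\ge1$ lies in the bounded interval $(\tilde w_1,0)$. By \eqref{eq:J}, both integrands are therefore at most
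\[
C'\,\Delta(\bv)\prod_{i=0}^M\Bigl[\e^{-|v_i|^3/12+C'|v_i|}\prod_{l=1}^M|v_i-\tilde w_l|^{k_l/2-1}\Bigr],
\]
with $C'$ independent of $N$ and $s$. This function is integrable on $\mathcal{V}$.

By dominated convergence, the ratio of integrals in \eqref{eq:scaled} converges for each $s$ to the ratio in \eqref{eq:mult}, which we call $\mathcal{R}(s)\ge0$. The numerators are bounded locally uniformly in $s$. The denominators are bounded below locally uniformly, as one sees by restricting to a fixed compact box in $\mathcal{V}$ and using \eqref{eq:lower} with $T$ large enough.

We may thus integrate \eqref{eq:scaled} between two continuity points $s<s'$ of $F_1(\,\cdot\,;\bw)$ and let $N\to\infty$:
\[
F_1(s;\bw)=F_1(s';\bw)\exp\left(-\frac12\int_s^{s'}\mathcal{R}(u)\,\dif u\right).
\]
Letting $s'\to\infty$ gives \eqref{eq:mult} at every continuity point. The integral of $\mathcal{R}$ over $(s,\infty)$ is finite, since $\mathcal{R}$ is locally bounded and $F_1(s;\bw)>0$ for large $s$. The right side of \eqref{eq:mult} is then continuous, so the equality holds for all $s$. \qed

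\subsection{Proof of Theorem \ref{th:painleve}}\label{sec:ppainleve}

Fix $s$. Take $r=0$ in Lemma \ref{le:tail} and let $N\to\infty$. This shows that $F_2(s;v)$ and $\partial_sF_2(s;v)$ are bounded for $v\ge0$, and are $O(\e^{-|v|^3/3+C|v|})$ for $v\le0$. By \eqref{eq:lax} and \eqref{eq:baik},
\[
F_2(s;v)=F_2(s)f,\qquad \partial_sF_2(s;v)=F_2'(s)f+F_2(s)q(s)g .
\]
As $F_2(s)$ and $q(s)$ are positive, $f$ and $g$ obey the same bounds. By \eqref{eq:lax}, each $f_j$ and $\partial_sf_j$ is a combination of $f$ and $g$ whose coefficients are polynomials in $v$. Hence the integrals defining $\A$ and $\B$ converge absolutely.

Now apply Theorem \ref{th:mult} with all $k_i=1$, so that $\bw[\bv]=\bv$. The Vandermonde factor in the bracket cancels the one in \eqref{eq:baik}. Each $v_i$ occurs in one row of the determinant and ranges over $(w_i,w_{i+1})$. Therefore
\[
\langle F_2(s;\bv)\rangle_s=F_2(s)\det\A(s),
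\]
and in particular $\det\A(s)>0$. Differentiating \eqref{eq:baik} row by row before integrating gives
\[
\langle\partial_sF_2(s;\bv)\rangle_s=F_2(s)\det\A(s)\left[\frac{F_2'(s)}{F_2(s)}+\tr\bigl(\A(s)^{-1}\B(s)\bigr)\right].
\]
Substitute the ratio into \eqref{eq:mult}, square, and use $F_2(+\infty)=1$. This gives \eqref{eq:painleve}. \qed

\end{document}
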